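# Large deviations for the largest eigenvalue of random matrices with dependent entries

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the upper tail, at speed $N$, of the largest eigenvalue of $N\times N$ random matrices whose entries may be non-Gaussian and dependent, and whose mean is any bounded matrix. The main assumption is a covariance bound that is uniform under tilting. Up to a factor $e^{o(N)}$ and an arbitrarily small shift of $x$, the probability that the largest eigenvalue of $X$ exceeds $x$ is the isoperimetric constant of the density $y\mapsto\mathbb E\,e^{-\langle y,(x-X)y\rangle/2}$ on $\mathbb R^N$. We deduce a comparison principle, a Gärtner–Ellis theorem with a finite-dimensional rate function, and an upper large deviation principle for linear pencils in convex multi-matrix models.

## 1. Introduction

### 1.1. Deformed ensembles with dependent entries: typical behavior.

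This paper computes the probability that the largest eigenvalue of
$$X_N=A+\frac1{\sqrt N}\sum_{i=1}^m\xi_iA_i \tag{1.1}$$
is atypically large. Here $A,A_1,\dots,A_m$ are deterministic real symmetric $N\times N$ matrices, and $\xi$ is a centered random vector whose coordinates need be neither Gaussian nor independent.

Deformed Wigner matrices have this form, as do matrices with a variance profile and Kronecker matrices. So do matrices whose entries are the spins of an Ising model, and linear combinations of matrices drawn jointly from an interacting multi-matrix model.

For independent or weakly dependent $\xi$, the typical spectrum is described by the matrix Dyson equation [AEK19, BBvH23]. For convex multi-matrix models it is described by a free Gibbs law [GS09]. We will not need either description.

### 1.2. History of large deviations for extreme eigenvalues.

The large deviation principle (LDP) for the top eigenvalue of the GOE is due to [BDG01], and rank-one deformations were treated in [Mai07]. Guionnet and Husson [GH20] reached sharp sub-Gaussian Wigner matrices by tilting with spherical integrals. Their method was applied to $A+UBU^*$ in [GM20].

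Our starting point is the work of McKenna [McK21], who applied this method to full-rank deformations. For non-Gaussian entries he needed a diagonal deformation, sharp sub-Gaussian laws, and deviations below a threshold. The threshold was removed in [HM24], and a deformed GOE with an outlier was treated in [BG24].

Tilting by a full spherical integral amounts to a Legendre transform, so it can only produce convex rate functions. This obstruction was met in [AGH21, Hus22]. Cook, Ducatez and Guionnet [CDG23] overcame it for Wigner matrices by restricting the integral to vectors with a prescribed localized part. Theirs is the closest earlier work. Further LDPs followed for variance profiles [DGH24], Gaussian Kronecker matrices [GHR25], and polynomials in Gaussian matrices [GHR26].

In each of these works the argument is designed for the model at hand, and the randomness comes from independent entries, Gaussian matrices or Haar conjugation. We know of no earlier result for general dependent, non-Gaussian entries.

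### 1.3. Large deviations through an isoperimetric problem.

We show that one formula governs all these ensembles with bounded covariance under tilts. Consider the annealed density
$$m_x(y)=\mathbb E\,e^{-\langle y,(x-X_N)y\rangle/2},\qquad y\in\mathbb R^N.$$
It is a superposition of Gaussian weights, one for each realization of $X_N$. Realizations with $\lambda_{\max}<x$ give integrable weights, which pile up to form a well. A realization with $\lambda_{\max}\ge x$ gives a weight that does not decay along its top eigenvector, so it leaks from the well to infinity. Our main theorem identifies the probability of a leak:
$$\mathbb P(\lambda_{\max}(X_N)\ge x)\ \approx\ \inf_\Omega\ \frac{\int_{\partial\Omega}m_x}{\int_\Omega m_x}.$$
As in Cramér's theorem, only scalar Laplace transforms enter, here those of the quadratic forms $\langle y,X_Ny\rangle$. Unlike a Legendre transform, the formula also detects non-convex rate functions.

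There are two difficulties. For the upper bound, we must show that leaks cross the boundary of every $\Omega$, without knowing where the well is. We do this by matching almost every realization with a nearby leaking one. For the lower bound, we need an $\Omega$ whose boundary sees only realizations with $\lambda_{\max}\approx x$. We take the set of $y$ for which the matrix tilted by $\langle y,X_Ny\rangle/2$ typically has $\lambda_{\max}$ below $x$.

Several ingredients are borrowed.

- The tilt is the Gaussian-integral form of the tilt in [GH20], and the choice of $\Omega$ extends the intermediate-value argument of [CDG23].
- Reading a spectral tail off a saddle point of an annealed action is the instanton heuristic of physics [ZL66].
- Section 4 uses Langevin dynamics as in [GS09].
- Section 5 uses stochastic localization [Eld13] and its Lipschitz dependence on the driving noise [MS24].
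- The path argument of Section 6 follows [HKS89].

Section 2 contains the results and two examples. Section 3 proves the main theorem from three concentration lemmas. Section 4 computes the free energies needed in the applications. Section 5 proves the concentration lemmas, and Section 6 derives the finite-dimensional rate function.

### Conventions.

We write $X=X_N$ and $\lambda=\lambda_{\max}(X)$. The operator, Hilbert–Schmidt and trace norms are $\|\cdot\|$, $\|\cdot\|_{\rm HS}$ and $\|\cdot\|_1$. Events are identified with Borel sets of matrices. Constants $C,c>0$ may depend on the fixed parameters of a statement, but never on $N$.

The main theorem applies to complex Hermitian matrices through their real form, and to largest singular values through symmetric dilation.

## 2. Main result

### 2.1. Assumptions.

Both assumptions are in force throughout, with a constant $\kappa$ independent of $N$. The number $m=m(N)$ is arbitrary.

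**Assumption 1.** We have $\|A\|\le\kappa$, and $\|\sum_iz_iA_i\|_{\rm HS}\le\kappa|z|$ for all $z\in\mathbb R^m$.

**Assumption 2.** For every $h\in\mathbb R^m$ and $t\ge0$, the measure $e^{\langle h,\xi\rangle-t|\xi|^2/2}\,\mathbb P(d\xi)$ is finite. After normalization, its covariance matrix has norm at most $\kappa$.

**Remark 2.1.** After centering, Assumption 2 holds for each of the following, and for vectors made of independent blocks of these types:

- independent, uniformly bounded variables with arbitrary laws;
- densities $e^{-W}$ with $\nabla^2W\succeq c>0$ [BL76];
- Ising measures proportional to $e^{\langle\sigma,J\sigma\rangle/2+\langle b,\sigma\rangle}$ on $\{\pm1\}^m$, with $\lambda_{\max}(J)-\lambda_{\min}(J)\le1-c$ [EKZ22];
- the indicator vector of a uniformly random basis of a matroid [AOV21].

We do not assume that the entries are sharp sub-Gaussian, that $A$ is diagonal or free of outliers, or that the empirical measure converges.

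### 2.2. Main result.

**Definition 2.2.** For $y\in\mathbb R^N$, set
$$K(y)=\log\mathbb E\,e^{\langle y,Xy\rangle/2},\qquad m_x(y)=e^{K(y)-x|y|^2/2},\qquad \frac{d\mathbb P_y}{d\mathbb P}=e^{\langle y,Xy\rangle/2-K(y)}.$$
Let $B_L$ be the centered ball of radius $\sqrt{LN}$. A *test function* is a nonzero Lipschitz function $f\ge0$ that vanishes outside $B_L$. Put
$$\rho_x(f)=\frac{\int|\nabla f|\,m_x}{\int f\,m_x},\qquad h_N(x,L)=\inf_f\rho_x(f).$$

By the coarea formula, $h_N(x,L)$ is also the infimum of $\int_{\partial\Omega}m_x/\int_\Omega m_x$ over smooth open sets $\Omega\subset B_L$. For independent $\xi_i$ with log-Laplace transforms $\Lambda_i$, the function $K$ is explicit:
$$K(y)=\tfrac12\langle y,Ay\rangle+\sum_i\Lambda_i\Big(\frac{\langle y,A_iy\rangle}{2\sqrt N}\Big).\tag{2.1}$$

**Theorem 2.3.** *For every $\varepsilon>0$ there is $L_0$ such that the following hold for each $L\ge L_0$ and all large $N$, uniformly for $x$ in a fixed compact interval.*

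1. *We have*
$$e^{-\varepsilon N}h_N(x+\varepsilon,L)-e^{-N/\varepsilon}\ \le\ \mathbb P(\lambda\ge x)\ \le\ e^{\varepsilon N}h_N(x,L)+e^{-N/\varepsilon}.\tag{2.2}$$
2. *Let $f$ be a test function with $\rho_x(f)\le e^{-\varepsilon N}$, and let $\pi_f$ be the probability measure proportional to $|\nabla f|\,m_x\,dy$. Then every event $\mathcal B\subset\{\lambda\ge x\}$ satisfies*
$$\mathbb P(\mathcal B)\le e^{\varepsilon N}\rho_x(f)\int\mathbb P_y(\mathcal B)\,\pi_f(dy)+e^{-N/\varepsilon}.$$

**Remark 2.4.** Suppose $-\frac1N\log h_N(x,L)\to I(x)$ as $N\to\infty$ and then $L\to\infty$. By (2.2), $\frac1N\log\mathbb P(\lambda\ge x)\to-I(x)$ at each continuity point of $I$.

The second part describes the mechanism of the deviation. At the exponential scale, the conditioned matrix is dominated by a mixture of rank-one tilts, with $y$ on the boundary of a near-optimal set.

The next definition extends the sharp sub-Gaussian condition to dependent entries.

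**Definition 2.5.** For sequences of functions $K,\bar K$ on $\mathbb R^N$, write $K\preccurlyeq\bar K$ if both of the following hold for every $L$:

- (i) $\sup_{B_L}(K-\bar K)\le o(N)$;
- (ii) $(\bar K-K)(y)/N\to0$ in probability when $y$ is a centered Gaussian vector, uniformly over covariance matrices with spectrum in $[1/L,L]$.

**Corollary 2.6.** *Let $X$ and $X'$ satisfy the assumptions, with $K\preccurlyeq K'$. Then for every $x$ and $\varepsilon>0$, and all large $N$,*
$$\mathbb P(\lambda_{\max}(X)\ge x)\le e^{\varepsilon N}\,\mathbb P(\lambda_{\max}(X')\ge x-\varepsilon)+e^{-N/\varepsilon}.$$
*This applies, for arbitrary $A$ and $A_i$, when the $\xi_i$ are independent with variance one and $\Lambda_i(t)\le t^2/2$, and $X'$ is obtained by making them standard Gaussian.*

When $K$ depends on finitely many parameters, so does the isoperimetric problem. Fix $q\ge1$ and let $N=qn$. Write $y=(y^1,\dots,y^q)$ with $y^a\in\mathbb R^n$, and let $Q(y)=(\langle y^a,y^b\rangle/n)_{a,b\le q}$.

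Let $k$ be a continuous function on positive semidefinite $q\times q$ matrices. For $Q\succ0$, set
$$F_x(Q)=\frac x2\operatorname{Tr}Q-\frac12\log\det Q-k(Q).$$
Define $\Gamma(x)$ as the depth of the deepest well of $F_x$:
$$\Gamma(x)=\sup\big\{b-F_x(Q):\ Q\text{ lies in a bounded connected component of }\{F_x<b\}\big\},$$
with $\sup\emptyset=0$.

**Theorem 2.7.** *Suppose that $K\preccurlyeq n\,k(Q(\cdot))$.*

1. *For all $x$ and $\varepsilon>0$,*
$$\limsup_{n\to\infty}\frac1n\log\mathbb P(\lambda\ge x)\le-\Gamma(x)\le\liminf_{n\to\infty}\frac1n\log\mathbb P(\lambda\ge x-\varepsilon).$$
2. *The eigenvalue $\lambda$ converges in probability to $r=\sup\{x:\Gamma(x)=0\}$. It satisfies the large deviation upper and lower bounds, at speed $n$ with rate $\Gamma$, for all closed and all open subsets of $\mathbb R$ contained in $(r,\infty)$.*
3. *Suppose also that the empirical measure converges in probability to a measure with right edge $r$. Then the full LDP holds, with the good rate function equal to $\Gamma$ on $[r,\infty)$ and to $+\infty$ elsewhere.*

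**Remark 2.8.** Our results have two limitations. We do not treat the event that an outlier moves down. Also, $h_N$ is in general an $N$-dimensional quantity, and we do not claim that its exponent converges.

No simple evaluation should be expected at this level of generality. Let $\xi$ be uniform on $\{\pm1\}^{N-1}$, let $T$ be a matrix of bounded norm, and take
$$X=\frac1{\sqrt N}\begin{pmatrix}0&(T\xi)^{\mathsf T}\\T\xi&0\end{pmatrix}.$$
Both assumptions hold, and $\lambda^2=|T\xi|^2/N$. So (2.2) contains the microcanonical entropy of every Ising model with bounded coupling matrix, including the Sherrington–Kirkpatrick model.

### 2.3. First example (deformed Wigner matrices).

Let $X=W/\sqrt N+D$, where $W$ is a Wigner matrix with bounded sharp sub-Gaussian entries and the variances of the GOE. Let $D$ have eigenvalues $d_1,\dots,d_q$, each of multiplicity $n$, and arbitrary eigenvectors. Write $D_0=\operatorname{diag}(d_1,\dots,d_q)$.

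Definition 2.5 does not depend on the choice of orthonormal basis. Hence Lemma 4.1 below shows that, in an eigenbasis of $D$, Theorem 2.7 applies with
$$k(Q)=\tfrac12\operatorname{Tr}(D_0Q)+\tfrac1{4q}(\operatorname{Tr}Q)^2.$$
On the slice $\operatorname{Tr}Q=qs$, the function $F_x$ is convex. It is minimized at $Q=(z(s)-D_0)^{-1}$, where $z(s)>\max_jd_j$ solves $\frac1q\sum_j(z-d_j)^{-1}=s$.

The minimum has derivative $\frac q2(x-s-z(s))$ in $s$, and $s+z(s)$ is convex. So there is at most one well, and the rate at speed $N$ is
$$\frac{\Gamma(x)}q=\frac12\int_0^\infty\big(x-s-z(s)\big)_+\,ds.$$
With $s=2\theta$, this is the rate function of [McK21], now without the requirement that $D$ be diagonal.

### 2.4. Second example (interacting multi-matrix models).

Let $V$ be a real polynomial in $p$ noncommuting variables. Assume that for some $c>0$ and every $n$, the function
$$\mathbf X\mapsto\operatorname{Tr}V(\mathbf X)-\frac c2\sum_a\operatorname{Tr}X_a^2$$
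is convex on $p$-tuples of real symmetric $n\times n$ matrices. The interaction need not be small. For instance, $V=X_1^2+X_2^2+g(X_1^2+X_2^2)^2$ is allowed for every $g\ge0$.

Draw $\mathbf X$ with density proportional to $e^{-n\operatorname{Tr}V}$. For fixed real symmetric $q\times q$ matrices $M_0,\dots,M_p$, let
$$X=M_0\otimes\mathrm{Id}+\sum_{a=1}^pM_a\otimes X_a.$$

**Theorem 2.9.** *This matrix satisfies Assumptions 1 and 2. Moreover $K(y)=n\,k_n(Q(y))$, where $k_n$ converges locally uniformly to a continuous function $k$. Consequently Theorem 2.7 applies: $\lambda$ converges to $r$, and satisfies an LDP on $(r,\infty)$ with rate $\Gamma$.*

For quadratic $V$, this is a Gaussian Kronecker model as in [GHR25]. For general $V$ we construct $k$ from the Langevin dynamics of the model, and do not have it in closed form.

**Question 2.10.** Does (2.2) hold for the centered adjacency matrix of a uniformly random regular graph whose degree is proportional to $N$?

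## 3. Proof overview

### 3.1. Tilted measures.

Write $H=x-X$ and $w_H(y)=e^{-\langle y,Hy\rangle/2}$. The basic identity is that, for every event $\mathcal A$,
$$\mathbb P_y(\mathcal A)\,m_x(y)=\mathbb E[\mathbf 1_{\mathcal A}\,w_H(y)].\tag{3.1}$$
The assumptions enter the proof of Theorem 2.3 only through the next three lemmas, which are proved in Section 5.

**Lemma 3.1.** *For each $L$ there is $C$ such that, for all $y\in B_L$ and all events $\mathcal A$,*
$$|K(y)|\le CN,\qquad|\nabla K(y)|\le C\sqrt N,\qquad\mathbb P_y(\mathcal A)\le e^{CN}\mathbb P(\mathcal A)^{1/2}.$$
*For each unit vector $e$, the variable $\langle e,(X-\mathbb E_yX)y\rangle$ is sub-Gaussian under $\mathbb P_y$, with variance proxy $C$. Finally,*
$$\lim_{t\to\infty}\limsup_{N\to\infty}\frac1N\log\mathbb P(\|X\|>t)=-\infty.$$

**Lemma 3.2.** *Fix $\delta,M>0$. For large $N$, every event $\mathcal A$ with $\mathbb P(\mathcal A)\ge e^{-MN}$ satisfies*
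$$\mathbb P\big(\operatorname{dist}_{\rm HS}(X,\mathcal A)\ge\delta\sqrt N\big)\le e^{-MN}.$$

**Lemma 3.3.** *Fix $\delta,M>0$. For large $N$, all $y\in\mathbb R^N$ and all $a\in\mathbb R$,*
$$\min\{\mathbb P_y(\lambda<a),\,\mathbb P_y(\lambda\ge a)\}\le8\big(\mathbb P_y(|\lambda-a|\le\delta)+e^{-MN}\big).$$
*Moreover, $\mathbb P(|\lambda-\operatorname{med}\lambda|>\delta)\le e^{-cN}$ for some $c=c(\delta)>0$.*

### 3.2. Gaussian weights on a ball.

We use the following isoperimetric inequality [DF91, LS93]. Let $w$ be log-concave on a ball $B$ of radius $R$, let $f$ be Lipschitz, and let $\mu$ be a median of $f$ under $w\mathbf 1_B$. Then
$$\int_B|f-\mu|\,w\le2R\int_B|\nabla f|\,w.\tag{3.2}$$

**Lemma 3.4.** *Let $f\ge0$ be Lipschitz and vanish outside the centered ball $B$ of radius $R$. Write $D(H)=\int|\nabla f|\,w_H$. Let $H'$ be a symmetric matrix with an eigenvalue $\le0$. Then:*

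1. $\int f\,w_{H'}\le R\,D(H')$.
2. *For every $H\succeq0$,*
$$\int f\,w_H\le4R\exp\Big(R\,N^{1/4}\|H-H'\|_{\rm HS}^{1/2}\Big)\big(D(H)+D(H')\big).$$

*Proof.* (1) Choose an eigenvector of $H'$ with eigenvalue $\le0$, and let $t$ be the coordinate along it. On each line in this direction, $w_{H'}$ is nondecreasing in $|t|$. So for $t\ge0$,
$$f(t)\,w_{H'}(t)\le\int_t^R|f'(s)|\,w_{H'}(s)\,ds,$$
and similarly for $t\le0$. Integrate over $t$ and over the lines.

(2) We first show that, for $H,E\succeq0$,
$$\int_Bw_{H+E}\ge e^{-R\sqrt{\operatorname{Tr}E}}\int_Bw_H.\tag{3.3}$$
Given $\eta>0$, let $P=H+E+\eta$ and
$$T=P^{-1/2}\big(P^{1/2}(H+\eta)P^{1/2}\big)^{1/2}P^{-1/2}.$$
Then $TPT=H+\eta$. Operator monotonicity of the square root gives $0\prec T\preceq\mathrm{Id}$, so $T$ maps $B$ into $B$. Also
$$\det T=\Big(\frac{\det(H+\eta)}{\det P}\Big)^{1/2}\ge e^{-\operatorname{Tr}E/(2\eta)}.$$
The substitution $y=Tz$ now gives $\int_Bw_{H+E}\ge e^{-\operatorname{Tr}E/(2\eta)-\eta R^2/2}\int_Bw_H$. Optimizing over $\eta$ proves (3.3).

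Next, let $H'_+$ be the positive part of $H'$, and put $E=|H-H'_+|$. Projection onto the positive semidefinite cone is a Hilbert–Schmidt contraction, so $\operatorname{Tr}E\le\sqrt N\|H-H'\|_{\rm HS}$. Furthermore,
$$w_{H+E}\le w_H,\qquad w_{H+E}\le w_{H'_+}\le w_{H'}.$$
Let $\mu$ be a median of $f$ under $w_H\mathbf 1_B$. Apply (3.2) to $w_H$, and apply part (1) to $H'_+$, which has a zero eigenvalue. This gives
$$\mu\int_Bw_{H+E}\le\int_B|f-\mu|\,w_H+\int f\,w_{H'_+}\le2R\,D(H)+R\,D(H').$$
Finally, $\int fw_H\le\mu\int_Bw_H+2R\,D(H)$ by (3.2). Combining these bounds with (3.3) proves the claim. ∎

### 3.3. The proof of the upper bound.

**Proposition 3.5.** *Fix $\varepsilon,L>0$. For large $N$, every test function $f$ and every event $\mathcal B\subset\{\lambda\ge x\}$ with $\mathbb P(\mathcal B)\ge e^{-N/\varepsilon}$ satisfy*
$$\mathbb P(\mathcal B)\le e^{\varepsilon N}\rho_x(f)\Big(\mathbb P(\mathcal B)+\int\mathbb P_y(\mathcal B)\,\pi_f(dy)\Big).$$

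*Proof.* Let $R=\sqrt{LN}$ and $D=D(x-X)$. By Markov's inequality, the event
$$\mathcal B'=\mathcal B\cap\{D\le2\,\mathbb E[D\mid\mathcal B]\}$$
has probability at least $\mathbb P(\mathcal B)/2$.

Put $\eta=\varepsilon^2/(4L)$, and let $\mathcal T$ be the set of matrices at Hilbert–Schmidt distance less than $\eta\sqrt N$ from $\mathcal B'$. By Lemma 3.2, $\mathbb P(\mathcal T^c)\le e^{-MN}$ for any fixed $M$ and large $N$. Lemma 3.1 then gives $\mathbb P_y(\mathcal T)\ge\frac12$ for all $y\in B_L$. By (3.1),
$$\int f\,m_x\le2\,\mathbb E\Big[\mathbf 1_{\mathcal T}\int f\,w_H\Big].$$

Let $X\in\mathcal T$. If $H$ has an eigenvalue $\le0$, apply Lemma 3.4(1) to $H$. Otherwise choose $X'\in\mathcal B'$ within distance $\eta\sqrt N$ of $X$, and apply Lemma 3.4(2) with $H'=x-X'$. In both cases,
$$\int f\,w_H\le4R\,e^{\varepsilon N/2}\big(D+2\,\mathbb E[D\mid\mathcal B]\big).$$
Hence, for large $N$,
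$$\int f\,m_x\le e^{\varepsilon N}\big(\mathbb ED+\mathbb E[D\mid\mathcal B]\big).$$
To conclude, note that (3.1) gives $\mathbb ED=\int|\nabla f|\,m_x$ and $\mathbb E[D\mathbf 1_{\mathcal B}]=\mathbb ED\cdot\int\mathbb P_y(\mathcal B)\,\pi_f(dy)$. ∎

Apply the proposition with $\varepsilon/2$ in place of $\varepsilon$. Bounding the parenthesis by $2$ gives the upper bound in (2.2), for every $L$. If $\rho_x(f)\le e^{-\varepsilon N}$, the term $\mathbb P(\mathcal B)$ on the right can be absorbed on the left. This gives Theorem 2.3(2).

### 3.4. The proof of the lower bound.

**Proposition 3.6.** *For every $\varepsilon>0$ there is $L_0$ such that the following holds for $L\ge L_0$ and large $N$, uniformly for $x$ in a fixed compact interval. If $\mathbb P(\lambda\ge x-\varepsilon)\le\frac12$, then there is a test function $f$ with*
$$\rho_x(f)\le e^{\varepsilon N}\,\mathbb P(\lambda\ge x-\varepsilon)+e^{-N/\varepsilon}.$$
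*Moreover, the probability measure proportional to $f\,m_x\,dy$ is within $o(1)$, in total variation, of a mixture of centered Gaussian laws whose covariances have spectrum in $[1/C,C]$.*

*Proof.* Put $\delta=\varepsilon/3$, $a=x-2\delta$ and $R=\sqrt{LN}$. Define
$$\mathcal A=\{\lambda<a\},\qquad\mathcal D=\{|\lambda-a|\le\delta\},\qquad p(y)=\mathbb P_y(\mathcal A).$$
We take $f=\chi p$, where $\chi(y)=\min\{1,(R-|y|)_+\}$.

*Step 1: the mass of $f$.* On $\mathcal A\cup\mathcal D$ we have $H\succeq\delta$, so
$$Z(X):=\int w_H=(2\pi)^{N/2}(\det H)^{-1/2}\le e^{CN}.$$
Let $\bar Z=\mathbb E[Z\mathbf 1_{\mathcal A}]$. Since $\mathbb P(\mathcal A)\ge\frac12$ and $\|X\|$ is tight, $\bar Z\ge e^{-CN}$.

By (3.1), $p\,m_x/\bar Z$ is a mixture of the Gaussian laws $\mathcal N(0,H^{-1})$ with $X\in\mathcal A$. Each of these gives $\{|y|>R-1\}$ probability at most $2^{N/2}e^{-\delta(R-1)^2/4}$. For $L\ge L_0(\varepsilon)$, this is at most $\frac18e^{-N/\varepsilon}$. Therefore
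$$\int f\,m_x\ge\tfrac12\bar Z,\qquad\int|\nabla\chi|\,p\,m_x\le\tfrac18e^{-N/\varepsilon}\bar Z.\tag{3.4}$$
If $C'$ is large, Lemma 3.1 shows that the matrices with $\|X\|>C'$ have weight $o(1)$ in this mixture. This proves the last assertion of the proposition.

*Step 2: the gradient of $p$.* For a unit vector $e$, let $Y=\langle e,(X-\mathbb E_yX)y\rangle$. Then
$$\langle e,\nabla p(y)\rangle=\mathbb E_y[Y\mathbf 1_{\mathcal A}]=-\mathbb E_y[Y\mathbf 1_{\mathcal A^c}].$$
Split according to whether $|Y|\le N$. By Lemma 3.1, $|\nabla p|\le N\min\{p,1-p\}+e^{-cN^2}$ on $B_L$. By Lemma 3.3, for any fixed $M$ and large $N$,
$$|\nabla p(y)|\le9N\big(\mathbb P_y(\mathcal D)+e^{-MN}\big).$$
Since $\int_{B_L}m_x\le e^{CN}$, identity (3.1) yields
$$\int\chi\,|\nabla p|\,m_x\le9N\big(\mathbb E[Z\mathbf 1_{\mathcal D}]+e^{(C-M)N}\big).\tag{3.5}$$

*Step 3: removing the determinant.* The event $\mathcal A'=\mathcal A\cap\{Z\le4\bar Z\}$ has probability at least $\frac14$. For $H,H'\succeq\delta$,
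$$|\log\det H-\log\det H'|\le\delta^{-1}\|H-H'\|_1\le\delta^{-1}\sqrt N\,\|H-H'\|_{\rm HS}.$$
So every $X\in\mathcal D$ within distance $\varepsilon\delta\sqrt N$ of $\mathcal A'$ has $Z(X)\le4e^{\varepsilon N/2}\bar Z$. By Lemma 3.2,
$$\mathbb E[Z\mathbf 1_{\mathcal D}]\le4e^{\varepsilon N/2}\bar Z\,\mathbb P(\mathcal D)+e^{(C-M)N}.$$
The constants $C$ do not depend on $M$. Choose $M$ large, and combine this bound with (3.4) and (3.5). Since $\mathcal D\subset\{\lambda\ge x-\varepsilon\}$, the result follows. ∎

*Proof of the lower bound in (2.2).* If $\mathbb P(\lambda\ge x)\le\frac12$, apply Proposition 3.6 at the level $x+\varepsilon$.

Otherwise, it is enough to show that $h_N(x+\varepsilon,L)\le e^{o(N)}$. The test function $\chi/m_{x+\varepsilon}$ has ratio at most
$$\Big(\frac R{R-1}\Big)^N+\sup_{B_L}|\nabla\log m_{x+\varepsilon}|,$$
and this is $e^{o(N)}$ by Lemma 3.1. ∎

*Proof of Corollary 2.6.* Fix a small $\varepsilon'<\varepsilon$. We may assume that $\mathbb P(\lambda_{\max}(X')\ge x-\varepsilon')\le\frac12$, since otherwise there is nothing to prove. Let $f$ be the test function that Proposition 3.6 provides for $X'$ and $\varepsilon'$, and use primes for quantities attached to $X'$.

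Condition (i) gives $\int|\nabla f|\,m_x\le e^{o(N)}\int|\nabla f|\,m'_x$. Condition (ii) and the last assertion of Proposition 3.6 give $\int f\,m_x\ge e^{-o(N)}\int f\,m'_x$. Hence $\rho_x(f)\le e^{o(N)}\rho'_x(f)$.

The upper bound in (2.2) for $X$ now gives the claim. The final statement of the corollary is Lemma 4.1. ∎

## 4. Free energy expansion

### 4.1. Independent coefficients.

**Lemma 4.1.** *Let the $\xi_i$ be independent with variance one and $\Lambda_i(t)\le t^2/2$. Let $K'$ correspond to standard Gaussian $\xi_i$. Then $K\preccurlyeq K'$.*

*Proof.* Let $t_i=\langle y,A_iy\rangle/(2\sqrt N)$. By (2.1), the bound $\Lambda_i\ge0$, and Taylor expansion,
$$0\le K'(y)-K(y)\le C\sum_i\min\{t_i^2,|t_i|^3\}.$$
This gives (i).

For (ii), let $y\sim\mathcal N(0,\Sigma)$ with $\|\Sigma\|\le L$. We use
$$\min\{t_i^2,|t_i|^3\}\le4(\mathbb Et_i)^2+8|t_i-\mathbb Et_i|^3.$$
Assumption 1 gives $\sum_i(\mathbb Et_i)^2\le\kappa^2\|\Sigma\|_{\rm HS}^2/(4N)\le C$. It also gives $\|A_i\|_{\rm HS}\le\kappa$ and $\sum_i\|A_i\|_{\rm HS}^2\le\kappa^2N^2$. By the moment bounds for Gaussian quadratic forms,
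$$\sum_i\mathbb E|t_i-\mathbb Et_i|^3\le CN^{-3/2}\sum_i\|A_i\|_{\rm HS}^3\le C\sqrt N.$$
Thus $\mathbb E(K'-K)\le C\sqrt N$, which proves (ii). ∎

### 4.2. Proof of Theorem 2.9.

Give $p$-tuples of matrices the Hilbert–Schmidt inner product, and let $\|\mathbf X\|=\max_a\|X_a\|$. The gradient $G$ of $\operatorname{Tr}V$ is a tuple of polynomials that do not depend on $n$. By convexity,
$$\langle G(\mathbf X)-G(\mathbf Y),\mathbf X-\mathbf Y\rangle\ge c\|\mathbf X-\mathbf Y\|_{\rm HS}^2.\tag{4.1}$$

*Step 1: the assumptions.* Integration by parts gives $\mathbb E\langle\mathbf X,G(\mathbf X)\rangle=p(n+1)/2$. With (4.1), this implies $\mathbb E\|\mathbf X\|_{\rm HS}^2\le Cn$. By orthogonal invariance, each $\mathbb EX_a$ is therefore a bounded multiple of the identity.

Let $\xi$ be the vector of coordinates of $\sqrt n(\mathbf X-\mathbb E\mathbf X)$ in an orthonormal basis. Then Assumption 1 holds. The law of $\xi$ is uniformly log-concave, so Assumption 2 holds by the Brascamp–Lieb inequality.

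*Step 2: reduction to corners.* Write $[Y]$ for the upper-left $q\times q$ corner of $Y$. For a tuple $\mathbf t$ of symmetric $q\times q$ matrices, let
$$\Psi_n(\mathbf t)=\frac1n\log\mathbb E\,e^{n\langle\mathbf t,[\mathbf X]\rangle},$$
and let $\mathbb P^{\mathbf t}$ be the correspondingly tilted law. By orthogonal invariance, $K=n\,k_n(Q)$ with
$$k_n(Q)=\tfrac12\operatorname{Tr}(M_0Q)+\Psi_n\big((\tfrac12Q^{1/2}M_aQ^{1/2})_{a\le p}\big).$$
We have $\Psi_n(0)=0$. The gradient $\nabla\Psi_n(\mathbf t)=\mathbb E^{\mathbf t}[\mathbf X]$ is bounded at $0$ and $c^{-1}$-Lipschitz. So it suffices to show that $\mathbb E^{\mathbf t}[\mathbf X]$ converges for each fixed $\mathbf t$.

*Step 3: dynamics.* Pad $\mathbf t$ with zeros, and let $\mathbf B$ be a standard Brownian motion on the space of tuples. The law $\mathbb P^{\mathbf t}$ is invariant for
$$d\mathbf X_s=(\mathbf t-G(\mathbf X_s))\,ds+\sqrt{2/n}\,d\mathbf B_s.$$
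Inequality (4.1) has three consequences, all in Hilbert–Schmidt norm.

- (a) For two solutions with the same noise and the same $\mathbf t$, the distance at time $s$ is at most $e^{-cs}$ times the initial distance.
- (b) Solutions with the same noise and initial value, and with sources $\mathbf t$ and $0$, stay within $\|\mathbf t\|_{\rm HS}/c$ of each other. Letting $s\to\infty$ gives $W_2(\mathbb P^{\mathbf t},\mathbb P^0)\le\|\mathbf t\|_{\rm HS}/c$.
- (c) The matrix $\mathbf X_s$ is a $(cn)^{-1/2}$-Lipschitz function of $\mathbf B$ in the Cameron–Martin norm.

Start the dynamics either from $0$ or from $\mathbb P^0$. If $\mathbf t=0$, then $\mathbf X_s$ is orthogonally invariant, and $\mathbb E\|\mathbf X_s\|_{\rm HS}^2\le Cn$ by (a). So its mean is bounded in operator norm.

Its quadratic forms on unit vectors are sub-Gaussian with variance proxy $C/n$, by (c) in the first case and by log-concavity in the second. A net argument gives
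$$\mathbb P(\|\mathbf X_s\|>C_0)\le e^{-n},$$
with $C_0$ independent of $s$ and $n$. By (b), this holds for general $\mathbf t$ after enlarging $C_0$.

*Step 4: polynomial approximation.* Fix a time $S$ and a small step $\eta$ dividing $S$. With probability tending to one, $\|\mathbf X_s\|\le C_0$ at all multiples of $\eta$ in $[0,S]$, and the noise term moves by at most $C\sqrt\eta$ in operator norm during each step.

On the set $\{\|\mathbf X\|\le C_0+1\}$, the map $G$ is bounded and Lipschitz in operator norm, uniformly in $n$. So for small $\eta$ the solution stays in this set. By Gronwall's lemma, the Euler scheme with step $\eta$ ends within $C_S\sqrt\eta$ of $\mathbf X_S$ in operator norm. Its output is a fixed polynomial in $\mathbf X_0$, $\mathbf t$ and finitely many independent GOE matrices.

*Step 5: convergence.* First take $\mathbf t=0$ and start from $0$. By (a) and Step 4, a tuple with law $\mathbb P^0$ can be approximated arbitrarily well by a fixed polynomial in independent GOE matrices. The approximation is in the norm $n^{-1/2}\|\cdot\|_{\rm HS}$, and both tuples have operator norm at most $C_0+1$ with probability tending to one.

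Let $P$ be any polynomial in a tuple of law $\mathbb P^0$ and further independent GOE matrices. By asymptotic freeness of GOE matrices [AGZ10, Section 5.4], $\frac1n\operatorname{Tr}P$ converges in probability to a constant. The family is orthogonally invariant with bounded norms, so $[P]$ converges to the same constant times $\mathrm{Id}_q$.

Now start from $\mathbb P^0$ with source $\mathbf t$. The corner of a word containing letters $t_a$ factorizes; for example, $[P\,t_aP']=[P]\,t_a[P']$. By Step 4, $[\mathbf X_S]$ therefore converges in probability to a constant. It is bounded in $L^2$, so its mean converges too.

Finally, (a) and (b) give
$$\big\|\mathbb E[\mathbf X_S]-\mathbb E^{\mathbf t}[\mathbf X]\big\|_{\rm HS}\le e^{-cS}\|\mathbf t\|_{\rm HS}/c,$$
uniformly in $n$. Let $S\to\infty$. ∎

## 5. Concentration and exponential tightness for tilted measures

### 5.1. Proof of Lemma 3.1.

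By the two assumptions, the function $T\mapsto\log\mathbb E\,e^{\operatorname{Tr}TX}$ has Hessian at most $\kappa^3/N$ in the Hilbert–Schmidt metric. Hence, for every symmetric $T$,
$$\log\mathbb E_y\,e^{\operatorname{Tr}T(X-\mathbb E_yX)}\le\frac{\kappa^3\|T\|_{\rm HS}^2}{2N},\qquad\|\mathbb E_yX-A\|_{\rm HS}\le\frac{\kappa^3|y|^2}{2N}.$$
Since $\nabla K(y)=(\mathbb E_yX)y$, this gives the bounds on $K$ and $\nabla K$, and the sub-Gaussian bound. The Cauchy–Schwarz inequality gives
$$\mathbb P_y(\mathcal A)\le\mathbb P(\mathcal A)^{1/2}\,e^{K(\sqrt2y)/2-K(y)}.$$
Lastly, a $\frac14$-net of the sphere yields $\mathbb P(\|X-A\|>t)\le2\cdot9^Ne^{-Nt^2/(8\kappa^3)}$. ∎

### 5.2. A Lipschitz approximation.

**Lemma 5.1.** *For all $\delta,M>0$ there is $C$, independent of $y$ and $N$, with the following property. Under $\mathbb P_y$, the matrix $X$ can be coupled with a matrix $\tilde X$ such that:*

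- *$\|X-\tilde X\|\le\delta$ with probability at least $1-e^{-MN}$;*
- *$\tilde X$ is a function of a Brownian motion, and is $CN^{-1/2}$-Lipschitz from the Cameron–Martin norm to the Hilbert–Schmidt norm.*

*Proof.* Under $\mathbb P_y$, the law of $\xi$ is a linear tilt of the original law. So it still satisfies the covariance bound in Assumption 2.

Let $\theta_s=s\xi+\beta_s$, where $\beta$ is an independent standard Brownian motion in $\mathbb R^m$. Given $(\theta_u)_{u\le s}$, the law of $\xi$ is proportional to $e^{\langle\theta_s,\xi\rangle-s|\xi|^2/2}\,\mathbb P_y(d\xi)$. Call its mean $b(s,\theta_s)$. The Jacobian of $b(s,\cdot)$ is the covariance of this law, so $b(s,\cdot)$ is $\kappa$-Lipschitz.

By the innovation theorem, $W_s=\theta_s-\int_0^sb(u,\theta_u)\,du$ is a standard Brownian motion. By Gronwall's lemma, $\theta_S$ is a $\sqrt S\,e^{\kappa S}$-Lipschitz function of $W$ in the Cameron–Martin norm. Set
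$$\tilde X=A+\frac1{S\sqrt N}\sum_i\theta_{S,i}A_i.$$
The second property follows from Assumption 1.

The difference $\tilde X-X=(S\sqrt N)^{-1}\sum_i\beta_{S,i}A_i$ is Gaussian. Its quadratic forms on unit vectors have variance at most $\kappa^2/(SN)$. Hence
$$\mathbb P_y(\|\tilde X-X\|>\delta)\le2\cdot9^Ne^{-\delta^2SN/(8\kappa^2)},$$
and it remains to choose $S$ large. ∎

Let $\Phi$ be $1$-Lipschitz in the Hilbert–Schmidt norm, and let $\varphi$ be smooth. Gaussian concentration and the Gaussian Poincaré inequality give
$$\mathbb P_y\big(|\Phi(\tilde X)-\mathbb E_y\Phi(\tilde X)|>u\big)\le2e^{-Nu^2/(2C^2)},\tag{5.1}$$
$$\operatorname{Var}_y\varphi(\Phi(\tilde X))\le\frac{C^2}N\,\mathbb E_y\,\varphi'(\Phi(\tilde X))^2.\tag{5.2}$$

### 5.3. Proof of Lemma 3.2.

Apply Lemma 5.1 with $y=0$, $\delta/4$ and $M+1$. Let $\Phi=\operatorname{dist}_{\rm HS}(\cdot,\mathcal A)$. Outside an event of probability $e^{-(M+1)N}$, we have $\|X-\tilde X\|_{\rm HS}\le\delta\sqrt N/4$.

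Therefore $\Phi(\tilde X)\le\delta\sqrt N/4$ with probability at least $e^{-MN}/2$. By (5.1), $\mathbb E\Phi(\tilde X)\le\delta\sqrt N/4+O(1)$. Applying (5.1) again gives
$$\mathbb P\big(\Phi(\tilde X)\ge3\delta\sqrt N/4\big)\le e^{-cN^2}.$$
Hence $\mathbb P(\Phi(X)\ge\delta\sqrt N)\le e^{-cN^2}+e^{-(M+1)N}\le e^{-MN}$ for large $N$. ∎

### 5.4. Proof of Lemma 3.3.

Apply Lemma 5.1 with $\delta/2$ and $M$. Put $\tilde\lambda=\lambda_{\max}(\tilde X)$ and $\gamma=\mathbb P_y(|\lambda-a|\le\delta)+e^{-MN}$.

Let $\varphi:\mathbb R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,a-\delta/2]$ and to $0$ on $[a+\delta/2,\infty)$, with $|\varphi'|\le2/\delta$. Outside an event of probability at most $\gamma$, we have both $\varphi(\tilde\lambda)=\mathbf 1_{\lambda<a}$ and $\varphi'(\tilde\lambda)=0$.

By (5.2), $\operatorname{Var}_y\varphi(\tilde\lambda)\le\gamma$ for large $N$. Hence $\operatorname{Var}_y\mathbf 1_{\lambda<a}\le4\gamma$. The first claim follows from $\min\{p,1-p\}\le2p(1-p)$.

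The second claim follows from Lemma 5.1, applied with $\delta/4$, and from (5.1) with $\Phi=\lambda_{\max}$. ∎

## 6. Properties of the rate function

In this section we prove Theorem 2.7. An invertible $q\times q$ matrix $T$ acts on $\mathbb R^N$ by $(Ty)^a=\sum_bT_{ab}y^b$. This map has Jacobian $|\det T|^n$, and $Q(Ty)=TQ(y)T^{\mathsf T}$.

We also recall the Wishart formula. The image of Lebesgue measure under $Q$ is $c_n(\det Q)^{(n-q-1)/2}\,dQ$, where $c_n=(2\pi e)^{N/2}e^{o(n)}$.

### 6.1. The upper bound in part (1).

Let $Q_0$ lie in a bounded component $\mathcal W$ of $\{F_x<b\}$, and take $0<\eta<b-F_x(Q_0)$. On bounded sets, $F_x\to\infty$ as $\det Q\to0$. So the closure of $\mathcal W$ is a compact set of positive definite matrices.

Choose a smooth $g\ge0$, compactly supported in $\mathcal W$, with $g=1$ on $\mathcal W\cap\{F_x\le b-\eta\}$. For large $L$, the function $f=g(Q(\cdot))$ is a test function. By (i) and the Wishart formula,
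$$\int|\nabla f|\,m_x\le(2\pi e)^{N/2}e^{-n(b-\eta)+o(n)}.$$

Now let $y\sim\mathcal N(0,Q_0\otimes\mathrm{Id})$. With probability tending to one, three things hold: $Q(y)=Q_0+o(1)$; $K(y)=nk(Q_0)+o(n)$, by (ii); and the Gaussian density at $y$ equals $(2\pi e)^{-N/2}(\det Q_0)^{-n/2}e^{o(n)}$. Therefore
$$\int f\,m_x\ge(2\pi e)^{N/2}e^{-nF_x(Q_0)-o(n)}.$$
By (2.2), $\limsup\frac1n\log\mathbb P(\lambda\ge x)\le F_x(Q_0)-b+\eta$. Optimize over $\eta$, $b$ and $Q_0$.

### 6.2. The lower bound in part (1).

We may assume that $\Gamma=\Gamma(x)$ is finite. Fix a small $\varepsilon'\le\varepsilon$, and consider those $n$ for which $\mathbb P(\lambda\ge x-\varepsilon')\le\frac12$; for the others there is nothing to prove.

Let $f$ be given by Proposition 3.6 for $\varepsilon'$, and let $\nu$ be the probability measure proportional to $f\,m_x\,dy$. By the last assertion of that proposition, there is a fixed compact set $\mathcal K$ of positive definite matrices with $\nu(Q(y)\in\mathcal K)\to1$.

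Fix $\eta>0$ and $Q\in\mathcal K$. By the definition of $\Gamma$, the component of $\{F_x<F_x(Q)+\Gamma+\eta\}$ containing $Q$ is unbounded. It is open and connected. So it contains a smooth path $(Q_t)_{t\in[0,1]}$ from $Q$ to a matrix of trace greater than $qL$.

Put $T_t=Q_t^{1/2}Q^{-1/2}$. By continuity, $Q$ has a bounded neighborhood $U$ such that, for all $Q'\in U$ and $t\in[0,1]$,
$$F_x(T_tQ'T_t^{\mathsf T})\le F_x(Q')+\Gamma+2\eta,\qquad\operatorname{Tr}(T_1Q'T_1^{\mathsf T})>qL.$$
Finitely many such neighborhoods cover $\mathcal K$. So for each large $n$, one of them satisfies $\nu(Q(y)\in U)\ge c$.

For this neighborhood, define
$$\mathcal G=\big\{y:\ Q(y)\in U,\ \ |K(T_ty)-nk(Q(T_ty))|\le\eta n\ \text{ for all }t\in[0,1]\big\}.$$
Then $\nu(\mathcal G)\ge c/2$ for large $n$. Indeed, (ii) applies to $T_ty$ for each $t$ in a finite grid. The remaining values of $t$ are covered by the gradient bound in Lemma 3.1 and the continuity of $k$.

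For $y\in\mathcal G$ and $t\in[0,1]$, the definition of $F_x$ gives
$$m_x(y)\le e^{n(\Gamma+4\eta)}\,m_x(T_ty)\,|\det T_t|^n.$$
Also $T_1y\notin B_L$, so $f(T_1y)=0$ and
$$f(y)\le C\sqrt n\int_0^1|\nabla f(T_ty)|\,dt.$$
Multiply these two bounds, integrate over $\mathcal G$, and change variables. This gives
$$\frac c2\int f\,m_x\le C\sqrt n\,e^{n(\Gamma+4\eta)}\int|\nabla f|\,m_x.$$
Thus $\rho_x(f)\ge e^{-n(\Gamma+5\eta)}$ for large $n$. Insert this into Proposition 3.6, and let $\eta$ and $\varepsilon'$ tend to zero.

### 6.3. Parts (2) and (3).

Part (1) implies that $\Gamma$ is nondecreasing. With Lemma 3.1, it also shows that $\Gamma$ vanishes for very negative $x$ and tends to infinity as $x\to\infty$. In particular $r$ is finite.

The function $\Gamma$ is lower semicontinuous. Indeed, let $\mathcal W$ be a bounded component of $\{F_x<b\}$ and let $\eta>0$. For $x'$ near $x$, we have $F_{x'}>b-\eta$ on $\partial\mathcal W$, so the well persists with almost the same depth. It follows that $\Gamma(r)=0$.

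For $x>r$, part (1) gives $\mathbb P(\lambda\ge x)\to0$. For $x<r$, it gives $\mathbb P(\lambda\ge x)\ge e^{-o(n)}$. By the second claim of Lemma 3.3, $\lambda\to r$ in probability.

For a closed set contained in $(r,\infty)$, the large deviation upper bound follows by applying part (1) at its minimum.

For the lower bound, let $x>r$ with $\Gamma(x)<\infty$. Take $\delta>0$ with $a=x-\delta>r$. Then $\mathbb P(\lambda<a)\to1$, while $\mathbb P(\lambda\ge a)\ge e^{-n\Gamma(x)-o(n)}$ by part (1). Lemma 3.3, with $y=0$ and $M$ large, gives
$$\mathbb P(|\lambda-x|\le2\delta)\ge e^{-n\Gamma(x)-o(n)}.$$
This proves part (2).

Finally, assume that the empirical measure converges to a measure with right edge $r$, and fix $\delta>0$. For some $c>0$, with probability tending to one, $X$ has at least $cN$ eigenvalues above $r-\delta$. By the Hoffman–Wielandt inequality, every matrix with $\lambda\le r-2\delta$ is at Hilbert–Schmidt distance at least $\delta\sqrt{cN}$ from this event.

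Lemma 3.2 now shows that $\frac1n\log\mathbb P(\lambda\le r-2\delta)\to-\infty$. Together with part (2), this proves part (3). ∎
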